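\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\title{Nodal Counts and Nodal Lengths of Liouville Eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
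\begin{document}
\maketitle

\begin{abstract}
We prove that for every $0<\gamma<2$, almost surely, the $n$th Dirichlet
eigenfunction of Liouville quantum gravity has $n^{1+o(1)}$ nodal
domains. Its nodal set has Euclidean length $n^{\theta+o(1)}$ in every
interior open set, where $\theta<1/2$ is an explicit KPZ exponent. Both
laws hold along the full sequence of eigenfunctions.
\end{abstract}

\section{Introduction}\label{sec:introduction}

By Courant's theorem, the $n$th eigenfunction of a surface has at most
$n$ nodal domains. There is no general converse: some spherical
harmonics of arbitrarily high degree have only two or three
\cite{Lewy}. Hoffmann-Ostenhof's problem, recorded in \cite{JZ}, asks
whether the count is at least unbounded, and Bogomolny and Schmit
\cite{BS} predict linear growth for chaotic systems. The companion
problem, due to Yau, concerns the length of the nodal set. We determine
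the growth exponents of both quantities for the Laplacian of Liouville
quantum gravity.

Linear growth of the count is known for random spherical harmonics
\cite{NS}. For certain negatively curved surfaces with a reflection
symmetry the count diverges, under a Lindel\"of hypothesis \cite{GRS} or
along a subsequence of density one \cite{JZ}. On smooth closed surfaces
the nodal length has order $\sqrt\lambda$, by \cite{Bruning} and
\cite{OAI}. For the Liouville Laplacian, Weyl's law was proved in
\cite{BW} and simplicity of the spectrum in \cite{Cai1}; the survey
\cite{Ber} raises the question of the local behaviour of its
eigenfunctions. To our knowledge, the only earlier nodal estimates that
apply to it are upper bounds of Courant type for Laplacians defined by
measures \cite{NZZ}. A Courant theorem for white noise potentials is
proved in \cite{Moench}.

Let $D\subset\CC$ be a bounded connected open set with smooth boundary,
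and let $G$ be its Green function, with
$-\Delta G(\cdot,y)=2\pi\delta_y$. Let $h$ be the Gaussian free field
(GFF) with covariance $G$, and let $h_r(x)$ denote its circle averages.
For $0<\gamma<2$, the Liouville measure is the Gaussian multiplicative
chaos (GMC)
\[
 \mu=\mu_h=\lim_{r\downarrow0}r^{\gamma^2/2}e^{\gamma h_r(x)}\,dx .
\]
Its eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ and real
eigenfunctions $\phi_n\in H_0^1(D)\cap C(\overline D)$ satisfy
\begin{equation}\label{eq:eigenpairs}
 -\Delta\phi_n=2\pi\lambda_n\phi_n\,\mu,\qquad
 \int_D\phi_i\phi_j\,d\mu=\delta_{ij}.
\end{equation}
Put $Z_n=\{x\in D:\phi_n(x)=0\}$. The nodal domains of $\phi_n$ are the
components of $D\setminus Z_n$, and $\cN_n(U)$ is the number of those
contained in $U$. Write $\cH^1$ for Euclidean length, and set
\begin{equation}\label{eq:exponents}
 Q=\frac2\gamma+\frac\gamma2,\qquad
 \zeta(q)=\gamma Qq-\frac{\gamma^2}{2}q^2,\qquad
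 \theta=\frac{Q-\sqrt{Q^2-2}}{\gamma}.
\end{equation}
Thus $\theta$ is the smaller root of $\zeta(q)=1$.

\begin{theorem}\label{thm:main}
Let $0<\gamma<2$. Almost surely, for every nonempty open set
$U\Subset D$,
\begin{equation}\label{eq:main-count}
 \lim_{n\to\infty}\frac{\log\cN_n(U)}{\log n}
 =\lim_{n\to\infty}\frac{\log\cN_n(D)}{\log n}=1
\end{equation}
and
\begin{equation}\label{eq:main-length}
 \lim_{n\to\infty}\frac{\log\cH^1(Z_n\cap U)}{\log n}=\theta .
\end{equation}
The same limits hold with $\log\lambda_n$ in place of $\log n$.
\end{theorem}

Courant's exponent is therefore attained with no exceptional subsequence.
Since $\zeta(1/2)=1+\gamma^2/8$, we have $\theta<1/2$, so Yau's law fails
for Euclidean length. For $\gamma=\sqrt{8/3}$ the exponent is
$(5-\sqrt{13})/4$. In general $1-\theta$ is the quantum scaling exponent
that the KPZ relation \cite{DS} assigns to a smooth curve. KPZ exponents
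also govern the boundary term of the expected heat trace \cite{BK}. The
theorem identifies exponents only; we do not prove $\cN_n(D)\ge cn$.

We begin with a polynomial lower bound on all spectral gaps. It allows
us to follow an eigenfunction under a local change of the field, and to
show that no eigenfunction drops by more than a power of $\lambda_n$ from
the boundary of a wavelength-size disc to its centre. We then construct
configurations of mass that force a small nodal domain on every solution
with this growth. Section~\ref{sec:final-proof} combines these facts with
local length bounds. The GMC estimates that count the configurations are
deferred to the appendices.

\section{Preliminaries}\label{sec:preliminaries}

Write $B_r=B(0,r)$ and
$\langle u,v\rangle_H=(2\pi)^{-1}\int\nabla u\cdot\nabla v\,dx$. Measures
on subsets of $\CC$ are extended by zero, and $V^{z,r}(E)=V(z+rE)$. We
refer to \cite{BP} for the Markov property of the GFF, the
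Cameron--Martin theorem and the rules
\begin{equation}\label{eq:scaling}
 \mu_{h+f}=e^{\gamma f}\mu_h\quad(f\text{ continuous}),\qquad
 \mu_h^{z,r}=r^{\gamma Q}\mu_{h(z+r\,\cdot)} .
\end{equation}

Fix $f_0\in C_c^\infty(B_1)$ with $0\le f_0\le1$ and $f_0=1$ on
$B_{1/2}$. The \emph{bumps} of radius $\rho$ are the elements of
\[
 \cF_\rho=\bigl\{f_0((\cdot-y)/\rho):
       y\in\rho\Z^2,\ B(y,\rho)\subset D\bigr\}.
\]
There are $O(\rho^{-2})$ of them, and each disc of radius $2\rho$ in $D$
contains the support of one. Every bump $f$ has $\|f\|_H=\|f_0\|_H$.
Splitting off the component of $h$ along $f$ gives
\begin{equation}\label{eq:slice}
 \mu=e^{\xi f}\mu^\perp,\qquad
 \xi\sim N(0,\gamma^2\|f_0\|_H^{-2})\text{ independent of }\mu^\perp .
\end{equation}

The measure $\mu$ is the Wick-normalized chaos times a deterministic
density lying between $\dist(x,\partial D)^{\gamma^2/2}$ and a constant.
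Subcritical chaos has finite moments of all orders below $4/\gamma^2$,
including negative orders. With Kahane's inequality
\cite[Theorems 2.1, 2.11 and 2.12]{RV}, this gives
\[
 \E\mu(B(x,r))^q\le C_qr^{\zeta(q)}\quad(1<q<4/\gamma^2),\qquad
 \E\mu(B(x,r))^{-1}\le Cr^{-C}
\]
for $r\le1$, the second bound provided $B(x,2r)\subset D$. Choose $q_0$
in this range with $\zeta(q_0)>2$, and
$0<\alpha<\min\{1,(\zeta(q_0)-2)/q_0\}$. Define
\[
 \|V\|_\alpha=\sup_{x\in\CC,\ 0<s\le1}s^{-\alpha}V(B(x,s)),
 \qquad\text{so that}\quad
 \|V^{z,r}\|_\alpha\le r^\alpha\|V\|_\alpha\quad(r\le1).
\]
Summing the moment bounds over dyadic grids shows that, for some
deterministic $\beta$,
\begin{equation}\label{eq:frostman}
 \E\|\mu\|_\alpha<\infty,\qquad
 \inf_{B(x,2r)\subset D}r^{-\beta}\mu(B(x,r))>0\quad\text{almost surely}.
\end{equation}
The first bound also holds, with the same $\alpha$, for the GFF of the
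unit disc and, on bounded sets, for the whole-plane GFF.

The parameter $L$ runs through the powers of two and is always assumed
large. Constants $c,C$ are deterministic and depend only on $D$ and
$\gamma$, unless stated otherwise. Call a measure $m$ on $D$
\emph{$L$-regular} if
\[
 \|m\|_\alpha\le L,\qquad
 m(B(x,r))\ge L^{-1}r^\beta\quad\text{whenever }B(x,2r)\subset D.
\]
Almost surely $\mu$ is $L$-regular for all large $L$. For an $L$-regular
$m$, the operator $\cG u=\int G(\cdot,y)u(y)\,m(dy)$ is positive,
injective and Hilbert--Schmidt on $L^2(m)$. Its eigenvalues are the
reciprocals of the numbers $\lambda_j(m)$ defined as in
\eqref{eq:eigenpairs}. Put $\alpha'=\alpha/5$.

\begin{lemma}\label{lem:polynomial}
If $m$ is $L$-regular, then $\cG u$ vanishes on $\partial D$ and
$\|\cG u\|_{C^{\alpha'}(\overline D)}\le L^C\|u\|_{L^2(m)}$. Moreover
$\lambda_1(m)\ge L^{-C}$, at most $L^C$ eigenvalues lie in $(0,2L]$, and
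their normalized eigenfunctions satisfy
\[
 L^{-1}\le\|\phi\|_\infty\le\|\phi\|_{C^{\alpha'}(\overline D)}\le L^C .
\]
\end{lemma}

\begin{proof}
We have $0\le G(x,y)\le C+\log^+(1/|x-y|)$ and
$|\nabla_xG(x,y)|\le C/|x-y|$. Let $s=|x-x'|^{1/2}$ be small. Outside
$B(x,s)$, the difference $G(x,\cdot)-G(x',\cdot)$ is $O(s)$. Its square
has $m$-integral at most $CLs^\alpha\log^2s$ over $B(x,s)$. The
Cauchy--Schwarz inequality gives the H\"older bound. The other claims
follow from $m(D)\le CL$, from
$\sum_j\lambda_j(m)^{-2}=\iint G^2\,dm\,dm\le CL^2$, and from
$\phi=\lambda\cG\phi$.
\end{proof}

\begin{lemma}\label{lem:counting}
Almost surely, $\#\{j:\lambda_j\le\lambda\}=O(\lambda\log\lambda)$ as
$\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $p_t^D$ be the Dirichlet heat kernel and
$G_\tau=2\pi\int_\tau^\infty p_t^D\,dt$, with $\tau\le1/2$. This kernel
defines a positive operator on $L^2(\mu)$ of trace at most
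$C\mu(D)\log(1/\tau)$. As in \cite[Section 5.1]{Cai2}, the Gaussian upper
bound gives $\int p_t^D(x,\cdot)\,d\mu\le C\|\mu\|_\alpha t^{\alpha/2-1}$.
By the Schur test, the operator with kernel $G-G_\tau$ has norm at most
$C\|\mu\|_\alpha\tau^{\alpha/2}$. Choose $\tau$ to make this equal to
$1/(2\lambda)$. The count is then at most $2\lambda$ times the trace of
$G_\tau$.
\end{proof}

A \emph{$V$-solution} in an open set is a continuous real function $\phi$
with $-\Delta\phi=2\pi\phi V$ in distributions. The next lemma adapts a
familiar planar device to measures: division by a positive solution
\cite{NPS,KSW}, followed by the similarity principle \cite{Vekua}. Put
$p=2+\alpha$.

\begin{lemma}\label{lem:local}
There is $\eta_0\in(0,1)$ such that the following holds for every open
$\Omega\subset B_4$ and every measure $V$ on $\Omega$ with
$\|V\|_\alpha\le\eta_0$.
\begin{enumerate}
\item[(i)] For bounded Borel $g$, the equation $-\Delta w=2\pi(w+g)V$ has
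a continuous solution with $\|w\|_\infty\le\|g\|_\infty/10$. There is a
$V$-solution $v$ in $B_4$ with $|v-1|\le1/10$ and
$\|\nabla v\|_{L^p}\le C$.
\item[(ii)] If $\phi$ is a $V$-solution in $\Omega$, then $u=\phi/v$
obeys the maximum and minimum principles, and
$\|u\|_{C^{1,\alpha'}(\Omega')}\le C_{\Omega,\Omega'}\sup_\Omega|u|$ for
$\Omega'\Subset\Omega$. Furthermore
\begin{equation}\label{eq:similarity}
 \partial u=e^\omega F,\qquad F\text{ holomorphic in }\Omega,\qquad
 \|\omega\|_\infty+\|\nabla\omega\|_{L^p}\le C .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Tg(x)=-\int\log|x-y|\,g(y)\,V(dy)$. This function is continuous, and
bounded by $C\eta_0\|g\|_\infty$ on $B_4$. For $s\le1$,
\[
 \int V(B(x,s))^p\,dx\le(\eta_0s^\alpha)^{p-1}\pi s^2V(\CC)
 \le C\eta_0^p\,s^{p+\alpha^2}.
\]
Summation over dyadic $s$ gives
$\|\nabla Tg\|_{L^p(B_4)}\le C\eta_0\|g\|_\infty$. For small $\eta_0$,
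the functions $w=(1-T)^{-1}Tg$ and $v=(1-T)^{-1}1$ satisfy (i).

Locally, a $V$-solution is a potential of this kind plus a harmonic
function, so it lies in $W^{1,p}_{\rm loc}$. Let
$\chi\in C_c^\infty(\Omega)$. Test the equation for $\phi$ with $\chi v$,
test the equation for $v$ with $\chi\phi$, and subtract. The result is
$\dv(v^2\nabla u)=0$. The coefficient $v^2$ is bounded in $C^{\alpha'}$,
because $\alpha'<1-2/p$. The maximum principle and the interior estimate
follow from \cite[Chapter 8]{GT}. Now
$\Delta u=-2v^{-1}\nabla v\cdot\nabla u$, so $u\in W^{2,p}_{\rm loc}$ and
$|\bar\partial\partial u|\le C|\nabla v||\partial u|$. Let $\omega$ be the
Cauchy transform of $\bar\partial\partial u/\partial u$, where the
quotient is set to zero off $\Omega\cap\{\partial u\ne0\}$. Since $p>2$,
it satisfies the bounds in \eqref{eq:similarity}. Finally,
$e^{-\omega}\partial u$ is holomorphic by Weyl's lemma.
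\end{proof}

\section{Polynomial spectral gaps}\label{sec:gaps}

Cai \cite[Section 5]{Cai2} showed that sums of logarithmic eigenvalues
are concave in the field, and integrated their second derivatives to
study the first gap. We apply this concavity to every gap.

\begin{proposition}\label{prop:gaps}
There is $C_1$ such that, almost surely, for all large $L$,
\begin{equation}\label{eq:gaps}
 \lambda_{n+1}-\lambda_n\ge L^{-C_1}
 \qquad\text{whenever }\lambda_n\le L .
\end{equation}
\end{proposition}

\begin{proof}
Fix $n$ and a bump $f$, and let
$J(s)=\sum_{i\le n}\log\lambda_i(e^{sf}\mu)$. By the min--max principle,
$J$ is $n$-Lipschitz. For linearly independent
$\psi_1,\dots,\psi_n\in H_0^1(D)\cap C(\overline D)$, the same principle
gives
\[
 J(s)\le\Phi(s):=\log\det\bigl(\langle\psi_i,\psi_j\rangle_H\bigr)
       -\log\det\Bigl(\int\psi_i\psi_je^{sf}\,d\mu\Bigr),
\]
with equality for the first $n$ eigenfunctions of $e^{sf}\mu$. By
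Andr\'eief's identity, the last determinant equals
\[
 \frac1{n!}\int_{D^n}\det(\psi_i(x_j))^2\,
        e^{s\sum_jf(x_j)}\,d\mu^{\otimes n},
\]
which is log-convex in $s$. Hence each $\Phi$ is concave, and so is $J$.

For $t>0$, set $X=2J(0)-J(t)-J(-t)\ge0$. Any concave $n$-Lipschitz
function $j$ satisfies
\[
 \int_\R\bigl[2j(s)-j(s+t)-j(s-t)\bigr]\,ds=t^2|j''|(\R)\le2nt^2 .
\]
Condition on $\mu^\perp$ in \eqref{eq:slice}. As $\xi$ has a bounded
density,
\begin{equation}\label{eq:second-difference}
 \E X\le Cnt^2 .
\end{equation}

We next bound $X$ from below. Put $g=\log(\lambda_{n+1}/\lambda_n)$. Let
$\psi^+$ maximize, and $\psi^-$ minimize, $\int f\psi^2\,d\mu$ among the
unit vectors of $\operatorname{span}(\phi_n,\phi_{n+1})\subset L^2(\mu)$.
Let $\kappa$ be the difference of the two extreme values. The functions
$\Phi^\pm$ built from $\phi_1,\dots,\phi_{n-1},\psi^\pm$ satisfy
\[
 \Phi^\pm(0)\le J(0)+g,\qquad
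 (\Phi^\pm)'(0)=-\sum_{i<n}\int f\phi_i^2\,d\mu-\int f(\psi^\pm)^2\,d\mu .
\]
By concavity, $J(\pm t)\le\Phi^\pm(0)\pm t(\Phi^\pm)'(0)$. Adding these
two inequalities yields
\begin{equation}\label{eq:kink}
 X\ge t\kappa-2g .
\end{equation}

Suppose that $\mu$ is $L$-regular, $\lambda_n\le L$ and
$g\le\varepsilon\le1/2$. Take $x$ with $|\phi_n(x)|\ge L^{-1}$, and let
$e=(\phi_n(x),\phi_{n+1}(x))^{\mathsf T}$. By Lemma~\ref{lem:polynomial},
there is a deterministic $\rho=L^{-C}$ such that $B(x,2\rho)\subset D$
and such that, on this disc, the matrix
$(\phi_i\phi_j)_{i,j\in\{n,n+1\}}$ is within $|e|^2/4$ of
$ee^{\mathsf T}$ in operator norm. For a bump $f\in\cF_\rho$ supported
there,
\[
 \kappa\ge\tfrac12|e|^2\int f\,d\mu
 \ge\kappa_0:=\tfrac12L^{-3}(\rho/2)^\beta .
\]
With $t=4\varepsilon/\kappa_0$, \eqref{eq:kink} gives $X\ge2\varepsilon$.
There are at most $L^C$ pairs $(n,f)$ to consider. By
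\eqref{eq:second-difference} and Markov's inequality,
\[
 \Pp\bigl\{\mu\text{ is $L$-regular, and }
 \log(\lambda_{n+1}/\lambda_n)\le\varepsilon
 \text{ for some }\lambda_n\le L\bigr\}\le L^C\varepsilon .
\]
Take $\varepsilon=L^{-C-1}$. The Borel--Cantelli lemma and the lower
bound on $\lambda_1$ finish the proof.
\end{proof}

Call a measure \emph{$L$-good} if it is $L$-regular and its eigenvalues
satisfy \eqref{eq:gaps}. Almost surely $\mu$ is $L$-good for all large
$L$.

\section{Local growth of eigenfunctions}\label{sec:growth}

In this section $m$ is $L$-good, its eigenpairs are
$(\lambda_j,\phi_j)$, and $(\lambda,\phi)=(\lambda_n,\phi_n)$ with
$\lambda\le L$. Let $A=\{1/4<|x|<4\}$. A disc $B(z,r)$ with
$B(z,4r)\subset D$ is \emph{admissible} for $\lambda$ if the measure
$V=\lambda m^{z,r}$ has the following two properties:
\begin{enumerate}
\item[(A1)] $\|V|_A\|_\alpha\le\eta_0$;
\item[(A2)] there is a $V$-solution $v_*$ in $B_4$ with $v_*(0)=1$ and
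$|v_*|\le L$.
\end{enumerate}
Such a disc is \emph{light} if $\|V|_{B_4}\|_\alpha\le\eta_0$. By
Lemma~\ref{lem:local}, this last condition implies (A1), (A2) and
\begin{equation}\label{eq:light-max}
 \sup_{B(z,r)}|\phi|\le2\max_{\partial B(z,r)}|\phi| .
\end{equation}

\begin{proposition}\label{prop:growth}
For each $b\ge1$ there is a constant $\Gamma_b$ with the following
property. For each $L$, let $\mathcal D_L$ be a deterministic family of at
most $L^b$ discs with radii in $[L^{-b},1]$. Almost surely, for all large
$L$, every eigenpair $(\lambda,\phi)$ of $\mu$ with $\lambda\le L$ and
every $B(z,r)\in\mathcal D_L$ admissible for $\lambda$ satisfy
\begin{equation}\label{eq:growth}
 \phi(z)\ne0,\qquad
 \max_{\partial B(z,r)}|\phi|\le L^{\Gamma_b}|\phi(z)| .
\end{equation}
\end{proposition}

An eigenfunction may be extremely small throughout the disc. All errors
below are therefore measured against its local size.

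\subsection{The response of a point value}

For $|\lambda'-\lambda|\le L^{-C_1}/2$, define
\[
 R_{\lambda'}u=\sum_{j\ne n}
 \frac{\langle u,\phi_j\rangle_{L^2(m)}}{\lambda_j-\lambda'}\,\phi_j ,
 \qquad R=R_\lambda .
\]
This operator has norm at most $2L^{C_1}$ on $L^2(m)$, and
$R_{\lambda'}u=\cG(\lambda'R_{\lambda'}u+u-\langle u,\phi\rangle\phi)$.
Lemma~\ref{lem:polynomial} and the resolvent identity give
\begin{equation}\label{eq:resolvent}
 \|R_{\lambda'}\|_{L^2(m)\to C(\overline D)}\le L^C,\qquad
 \|R_{\lambda'}-R\|_{L^2(m)\to C(\overline D)}\le L^C|\lambda'-\lambda| .
\end{equation}

\begin{lemma}\label{lem:response}
There is $C_2$ such that the following holds. Let $f$ be a bump,
$M=\max_{\supp f}|\phi|$ and $|s|\le L^{-C_2}$. An eigenfunction of
$e^{sf}m$ for its $n$th eigenvalue has a nonzero multiple
$\widetilde\phi$ with
\[
 \max_{\supp f}|\widetilde\phi|\le2M,\qquad
 \|\widetilde\phi-\phi-s\lambda R(f\phi)\|_\infty\le L^{C_2}s^2M .
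\]
\end{lemma}

\begin{proof}
Let $(\lambda',\widetilde\phi)$ be the perturbed eigenpair. The min--max
principle gives $|\lambda'-\lambda|\le2L|s|$. Computing
$\langle\widetilde\phi,\phi_j\rangle_H$ from both eigenvalue equations, we
get
\[
 (\lambda_j-\lambda')\langle\widetilde\phi,\phi_j\rangle_{L^2(m)}
 =\lambda'\langle(e^{sf}-1)\widetilde\phi,\phi_j\rangle_{L^2(m)} .
\]
Since $m$ has full support, it follows that for some $a\in\R$,
\begin{equation}\label{eq:perturbed}
 \widetilde\phi=a\phi+\lambda'R_{\lambda'}\bigl((e^{sf}-1)\widetilde\phi\bigr)
 \quad\text{on }\overline D .
\end{equation}
By \eqref{eq:resolvent}, the last term is bounded by
$L^C|s|\max_{\supp f}|\widetilde\phi|$, and $L^C|s|\le1/2$ if $C_2$ is
large. Hence $a\ne0$, and we normalize so that $a=1$. This gives the first
bound, and also $\|\widetilde\phi-\phi\|_\infty\le L^C|s|M$. In the last
term of \eqref{eq:perturbed}, replace $\widetilde\phi$ by $\phi$, then
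$e^{sf}-1$ by $sf$, then $\lambda'R_{\lambda'}$ by $\lambda R$. Each
replacement costs at most $L^Cs^2M$.
\end{proof}

\subsection{A bump with large response}

\begin{lemma}\label{lem:transversal}
For each $b\ge1$ there are $C_3,C_4$ such that the following holds. Let
$B(z,r)$ be admissible for $\lambda$, with $L^{-b}\le r\le1$, and assume
\[
 M_0:=\max_{\partial B(z,r)}|\phi|\ge\exp(-L^b),\qquad
 |\phi(z)|\le L^{-C_3}.
\]
Then some bump $f$ of radius $\rho=L^{-C_3}$ satisfies
\[
 M:=\max_{\supp f}|\phi|\ge M_0/2,\qquad
 |\lambda R(f\phi)(z)|\ge L^{-C_4}M .
\]
\end{lemma}

\begin{proof}
Here the constants $C$ may depend on $b$, but not on $C_3$, which is
chosen last. By \eqref{eq:resolvent}, $Ru(z)=\int wu\,dm$ for some $w$
with $\|w\|_{L^2(m)}\le L^C$. Comparison of coefficients in the basis
$(\phi_j)$ shows that
\begin{equation}\label{eq:kernel}
 w=G(z,\cdot)+\cG\bigl(\lambda w-\phi(z)\phi\bigr).
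\end{equation}
We use the right side to define $w$ everywhere off $z$. We look for a disc
on which $w$ and $\phi$ both have constant sign and are not too small.
From now on, points are described in the coordinate $x\mapsto z+rx$,
except that $\phi(z)$ still denotes the value at the centre. By
\eqref{eq:kernel}, $|w|\le L^C$ on $A$.

\emph{Step 1: $w$ is not small on the annulus.}
Let $\chi=f_0(\cdot/2)$ and $\psi=\chi v_*$. Then
$-\Delta\psi=2\pi(\psi V+k\,dx)$, where
$2\pi k=-2\nabla\chi\cdot\nabla v_*-v_*\Delta\chi$. The function $k$ is
supported in $A'=\{1\le|x|\le2\}$. Lemma~\ref{lem:local} on $A$ gives
$\|k\|_{L^2}\le CL$. Both $\psi$ and $w$ are Green potentials, so the
symmetry of $G$ yields
\[
 \int wk\,dx=1-\phi(z)\int\psi\phi\,dm .
\]
The last integral is at most $L^2$ in modulus. For $C_3\ge3$ we obtain
$\max_{A'}|w|\ge c/L$.

On $A$ we have $-\Delta w=2\pi(w+g)V$ with $g=-\phi(z)\phi/\lambda$.
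Lemma~\ref{lem:local}(i) lets us write
\begin{equation}\label{eq:w-split}
 w=w_1+vu,\qquad|w_1|\le L^{C-C_3},
\end{equation}
where $vu$ is a $V$-solution in $A$. For large $C_3$, it follows that
$\sup_A|u|\le L^C$ and $\max_{A'}|u|\ge L^{-2}$.

\emph{Step 2: a circle on which $u$ is nondegenerate.}
Choose $y_0\in\partial B_1$ with $|\phi(y_0)|=M_0$. We claim that
\begin{equation}\label{eq:nondegenerate}
 |u|+|\nabla u|\ge L^{-C}
\end{equation}
on some circle with centre $y_0$ and radius below $1/25$. Let
$A''=\{1/2\le|x|\le3\}$. If $|\nabla u|\le L^{-3}$ on $A''$, then
$|u|\ge L^{-3}$ on $A''$ and every such circle works. Otherwise the
holomorphic function $F$ in \eqref{eq:similarity} has modulus at least
$cL^{-3}$ at a point of $A''$, and at most $L^C$ on a fixed neighbourhood
of $A''$. A bounded number of applications of the three circles theorem
produces $y\in B(y_0,1/100)$ with $|F(y)|\ge L^{-C}$.

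Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Levin} says
that if $|F|\le E$ on $B(y,6s)$, then $|F|\ge E(|F(y)|/E)^C$ on $B(y,s)$,
outside discs whose radii sum to at most $s/100$. Take $s=1/20$. Some
circle about $y_0$ of radius below $1/25$ misses the exceptional discs,
which proves the claim.

\emph{Step 3: a disc on which $\phi$ is almost constant.}
By the maximum principle for $\phi/v$, the circle contains a point $y_1$
with $|\phi(y_1)|\ge\frac9{11}M_0$. The $C^{1,\alpha'}$ bound for $u$
extends \eqref{eq:nondegenerate}, with a larger $C$, to a disc
$B(y_1,s_1)$ with $s_1=L^{-C}$. Let $s_2=s_1L^{-b-1}$. Start at $y_1$ and,
for as long as possible, move by less than $s_2$ to a point where $|\phi|$
is more than twice as large. Since $M_0\ge\exp(-L^b)$ and
$\|\phi\|_\infty\le L^C$, there are at most $2L^b$ moves. The final point
$y_2$ satisfies
\[
 B(y_2,s_2)\subset B(y_1,s_1),\qquad
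 |\phi(y_2)|\ge\tfrac9{11}M_0,\qquad
 \sup_{B(y_2,s_2)}|\phi|\le2|\phi(y_2)| .
\]
Rescale $B(y_2,s_2)$ to the unit disc. The H\"older bounds of
Lemma~\ref{lem:local} then give
\begin{equation}\label{eq:almost-constant}
 |\phi/\phi(y_2)-1|\le1/4\quad\text{on }B(y_2,2cs_2).
\end{equation}

By \eqref{eq:nondegenerate} and the $C^{1,\alpha'}$ bound, some
$y_3\in B(y_2,cs_2)$ has $|u(y_3)|\ge L^{-C}$. Indeed, either $y_2$ will
do, or we move a distance $L^{-C}$ from it in one of the directions
$\pm\nabla u(y_2)$. Thus $|vu|\ge L^{-C}$ on a disc of radius $L^{-C}$
about $y_3$, contained in $B(y_2,2cs_2)$.

Now choose $C_3$ so large that, by \eqref{eq:w-split}, $|w_1|\le|vu|/2$ on
this disc, and that its radius in the original coordinates exceeds
$2\rho$. Take $f\in\cF_\rho$ supported in it. Then $w\phi$ has constant
sign on $\supp f$. By \eqref{eq:almost-constant} and $L$-regularity, we
get $M\ge M_0/2$ and $|\lambda\int wf\phi\,dm|\ge L^{-C}\rho^\beta M$.
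\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}

We first prove \eqref{eq:growth} under the extra assumption
\begin{equation}\label{eq:extra}
 M_0=\max_{\partial B(z,r)}|\phi|\ge\exp(-L^b).
\end{equation}
Fix an index $n$, a centre $z$, a bump $f$ of radius $L^{-C_3}$, and
$\varepsilon>0$. Call $m$ \emph{exceptional} if it is $L$-good,
$\lambda_n(m)\le L$, and
\[
 M>0,\qquad|\phi(z)|\le\varepsilon M,\qquad
 |\lambda R(f\phi)(z)|\ge L^{-C_4}M,
\]
where $M=\max_{\supp f}|\phi|$. These conditions do not depend on the
normalization of $\phi$. Suppose that $m$ and $e^{sf}m$ are both
exceptional and $|s|\le\ell:=L^{-C_2-C_4}/2$. By
Lemma~\ref{lem:response},
\[
 \tfrac12|s|L^{-C_4}M\le|\widetilde\phi(z)-\phi(z)|\le3\varepsilon M .
\]
Hence the set of $\xi$ for which $e^{\xi f}\mu^\perp$ is exceptional meets
each interval of length $\ell$ in a set of diameter at most
$6L^{C_4}\varepsilon$. By \eqref{eq:slice},
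\[
 \Pp\{\mu\text{ is exceptional}\}\le CL^{C_2+2C_4}\varepsilon .
\]
The number of triples $(n,z,f)$ is at most a power of $L$ depending only
on $b$. Take $\varepsilon=L^{-C_5}$ with $C_5=C_5(b)$ large. Almost
surely, for all large $L$, the measure $\mu$ is then exceptional for no
triple. If \eqref{eq:extra} holds and \eqref{eq:growth} fails for a large
enough $\Gamma_b$, then
$|\phi(z)|\le\min\{L^{-C_3},\varepsilon M_0/2\}$. By
Lemma~\ref{lem:transversal}, $\mu$ is exceptional for some triple. This is
a contradiction.

It remains to remove \eqref{eq:extra}. Let $r_0=L^{-b_0}$ with
$b_0\ge b+1$. We take $b_0$ so large that $L^2r_0^\alpha\le\eta_0$ and
that, by Lemma~\ref{lem:polynomial}, the maximum of $|\phi|$ is attained
at distance at least $10r_0$ from $\partial D$. Every disc $B(y,r_0)$ with
$B(y,4r_0)\subset D$ is then light. Add to $\mathcal D_L$ the discs
$B(y,r_0)$ for which $y$ lies in $D\cap\frac{r_0}4\Z^2$ or is the centre
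of a member of $\mathcal D_L$. The first part applies to the enlarged
family with $b'=2b_0+1$. By \eqref{eq:light-max}, each added light disc
satisfies
\begin{equation}\label{eq:chain}
 \sup_{B(y,r_0)}|\phi|\ge2\exp(-L^{b'})
 \quad\Longrightarrow\quad
 |\phi(y)|\ge L^{-C}\sup_{B(y,r_0)}|\phi|,
\end{equation}
with $C$ depending on $b$.

Let $B(z,r)\in\mathcal D_L$ be admissible. Since $D$ is smooth and
connected, a maximum point of $|\phi|$ can be joined to $z$ by a chain of
at most $C/r_0$ centres of added light discs, with steps shorter than
$r_0$. Start from $\|\phi\|_\infty\ge L^{-1}$ and apply \eqref{eq:chain}
inductively. At each point of the chain,
\[
 |\phi(y)|\ge\exp(-CL^{b_0}\log L)\ge2\exp(-L^{b'}),
\]
so the induction continues up to $z$. In particular
$|\phi(z)|\ge\exp(-L^{b'})$. If $M_0<\exp(-L^{b'})$, this already proves
\eqref{eq:growth}. Otherwise the first part, with $b'$ in place of $b$,
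proves it. \qed

\section{Traps for nodal domains}\label{sec:traps}

A trap consists of several small concentrated masses inside a long,
nearly empty annulus. Each mass has size reciprocal to the logarithm of
its radius, as for planar point interactions. At this size it reverses
the sign of a solution at its own location and has little effect
elsewhere.

Let $A_0=B_2$ and $A_i=\{2^i\le|x|<2^{i+1}\}$ for $i\ge1$, and define
\[
 \|V\|_*=\sup_{i\ge0}\bigl\|(V|_{A_i})^{0,2^i}\bigr\|_\alpha .
\]
Fix an integer $K\ge1$ and put $x_j=\frac12e^{2\pi\mathrm ij/(2K+1)}$ for
$0\le j\le2K$. For small $\eta>0$, let $\varepsilon=\exp(-\eta^{-2})$.
Given a measure $V$ on $B_P$ with $\|V\|_\alpha<\infty$, let $V_j$ be its
restriction to $B(x_j,\varepsilon)$, and set $V_*=V-\sum_jV_j$ and
$a_j=\eta^{-2}V_j(\CC)$. We call $V$ an \emph{$\eta$-trap} on $B_P$ if,
for all $j$,
\begin{equation}\label{eq:trap}
 \|V_*\|_*\le\eta,\qquad2\le a_j\le100,\qquad
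 \sup_x\int\log^+\frac{\varepsilon}{|x-y|}\,V_j(dy)\le\eta .
\end{equation}
A measure lying between two $\eta$-traps is again an $\eta$-trap.

\begin{lemma}\label{lem:trap}
Let $\eta$ be small enough in terms of $K$, let $P\ge\eta^{-2}$, and let
$V$ be an $\eta$-trap on $B_P$.
\begin{enumerate}
\item[(i)] There is a $V$-solution $v_*$ in $B_P$ with $v_*(0)=1$ and
$|v_*|\le C_KP^{1/2}$.
\item[(ii)] If a $V$-solution $\phi\in C(\overline{B_P})$ satisfies
$\phi(0)\ne0$ and $\max_{\partial B_P}|\phi|\le P^K|\phi(0)|$, then $\phi$
has a nodal domain compactly contained in $B_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$, but not on $\eta$ or $P$. Put
$\langle x\rangle=\max\{1,|x|\}$. For $k\in\{0,K\}$, equip
$C(\overline{B_P})$ with the norm
$\|\phi\|=\sup_x\langle x\rangle^{-k-1/2}|\phi(x)|$. Define
$T\phi(x)=\int N(x,y)\phi(y)\,V(dy)$, where $N$ is the Weierstrass kernel
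\[
 N(x,y)=\begin{cases}
 -\log|x-y|,&|y|\le1,\\
 -\log|1-x/y|-\operatorname{Re}\sum_{i=1}^k(x/y)^i/i,&|y|>1.
 \end{cases}
\]
Since $-\Delta N(\cdot,y)=2\pi\delta_y$, a function $\phi$ is a
$V$-solution exactly when $(1-T)\phi$ is harmonic. The kernel satisfies
\[
 |N(x,y)|\le C\begin{cases}
 (\langle x\rangle/\langle y\rangle)^{k+1},
      &\langle y\rangle\ge2\langle x\rangle,\\
 (\langle x\rangle/\langle y\rangle)^{k+1/4},
      &\langle x\rangle\ge2\langle y\rangle,\\
 1+\log^+(\langle x\rangle/|x-y|),&\text{otherwise}.
 \end{cases}
\]
Multiply by $\langle y\rangle^{k+1/2}$ and integrate against $V_*$ over
each $A_i$. The resulting series is dominated by geometric ones, so $V_*$
contributes an operator of norm at most $C\eta$ to $T$.

For the other masses, put
\[
 \ell_j(x)=\min\Bigl\{1,
 \frac{\log^+(\eta/|x-x_j|)}{\log(\eta/\varepsilon)}\Bigr\}.
\]
This function equals one on $B(x_j,\varepsilon)$ and vanishes off
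$B(x_j,\eta)$. The discs $B(x_j,\eta)$ are disjoint and avoid $0$. Let
$y\in B(x_j,\varepsilon)$. Comparing both terms on the left below with
$-\log\max\{|x-x_j|,\varepsilon\}$, we obtain
\[
 \bigl|-\log|x-y|-\eta^{-2}\ell_j(x)\bigr|
 \le C\log\frac{\langle x\rangle}\eta+\log^+\frac\varepsilon{|x-y|}.
\]
Let $\bar\phi_j$ denote the average of $\phi$ with respect to $V_j$. By
\eqref{eq:trap}, $\|T-S\|\le C\eta$, where
$S\phi=\sum_ja_j\bar\phi_j\ell_j$. Direct substitution shows that
\[
 (1-S)^{-1}F=F-\sum_j\frac{a_j}{a_j-1}\bar F_j\ell_j ,
\]
an operator of norm at most $3$. Hence $1-T$ is invertible, and
\begin{equation}\label{eq:trap-inverse}
 \Bigl\|(1-T)^{-1}F-F+\sum_j\frac{a_j}{a_j-1}\bar F_j\ell_j\Bigr\|
 \le C\eta\|F\| .
\end{equation}

For (i), take $k=0$. The solution $(1-T)^{-1}1$ has bounded norm and
equals $1+O(\eta)$ at the origin. Divide by this value.

For (ii), take $k=K$ and let $F=(1-T)\phi$, which is harmonic and nonzero.
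Normalize so that $\|F\|=1$. Then $|\phi(0)|\le C$. The growth assumption,
\eqref{eq:trap-inverse} and $P\ge\eta^{-2}$ give
\[
 \max_{\partial B_P}|F|\le CP^K+C\eta P^{K+1/2}\le C\eta P^{K+1/2}.
\]
Let $F_K$ be the Taylor polynomial of $F$ of degree $K$ at the origin.
Interior estimates for harmonic functions give
\[
 |F(x)-F_K(x)|\le C(|x|/P)^{K+1}\max_{\partial B_P}|F|
 \le C\eta|x|^{K+1/2},\qquad x\in B_P .
\]
Thus $\|F_K\|\ge1/2$. A harmonic polynomial of degree at most $K$ is
determined by its values at $2K+1$ points of a circle. Therefore
$\|F_K\|\le C\max_j|F_K(x_j)|$, and $|F(x_j)|\ge c$ for some $j$. Since
$|\nabla F|\le C$ on $B_{3/4}$, \eqref{eq:trap-inverse} yields
\[
 \phi=F(x_j)+O(\eta)\quad\text{on }\partial B(x_j,\eta),\qquad
 \phi(x_j)=-\frac{F(x_j)}{a_j-1}+O(\eta).
\]
For small $\eta$ these values have opposite signs. The nodal domain
containing $x_j$ therefore lies in $B(x_j,\eta)$.
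\end{proof}

For a nonempty open set $U\Subset D$, let
$\Lambda_r(U)=\{z\in3r\Z^2:B(z,r)\subset U\}$. In the next lemma, proved
in Appendix~\ref{sec:trap-probability}, it is essential that $C_6$ does
not depend on $K$.

\begin{lemma}\label{lem:many-traps}
There is $C_6=C_6(\gamma)\ge1$ such that the following holds for every
$K$, every $\eta$ small enough in terms of $K$, and every
$0<\delta<1/C_6$. Put $r=L^{-1/(2-\gamma^2/2)}$ and $P=L^\delta$. Almost
surely, for all large $L$, there are at least $L^{1-C_6\delta}$ points
$z\in\Lambda_r(U)$ such that $\lambda\mu^{z,r/P^2}$ is an $\eta$-trap on
$B_{4P}$ for all $\lambda\in[L/2,L]$.
\end{lemma}

\section{Nodal length and nodal count}\label{sec:nodal}

\subsection{Local length bounds}

The upper bound below uses an integration by parts in the spirit of Dong
\cite{Dong}.

\begin{lemma}\label{lem:length}
Let $\phi$ be a $V$-solution in $\Omega$, with zero set $Z$.
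\begin{enumerate}
\item[(i)] If $\Omega=B_4$, $\|V\|_\alpha\le\eta_0$ and $\phi(0)\ne0$, then
\[
 \cH^1(Z\cap B_{1/4})\le C(1+N),\qquad
 N=\log\frac{\sup_{B_1}|\phi|}{|\phi(0)|}.
\]
\item[(ii)] If $\Omega=B_{1/2}$, $\|V\|_\alpha<\infty$ and
$V(B_{1/8})\ge1+\|f_0\|_H^2$, then
$\cH^1(Z)\ge c\|V\|_\alpha^{-1/\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $Z$ meets $B_{1/4}$. In the notation of
Lemma~\ref{lem:local}, we then have $\sup_{B_{1/4}}|F|\ge c|\phi(0)|$ and
$\sup_{B_{3/4}}|F|\le C\sup_{B_1}|\phi|$. By the Poisson--Jensen formula,
$F$ has at most $C(1+N)$ zeros $y_i$ in $B_{5/8}$, and
$|F'/F-\sum_i(x-y_i)^{-1}|\le C(1+N)$ on $B_{1/2}$. The unit vector field
\[
 X=\frac{\nabla u}{|\nabla u|}
  =e^{-\mathrm i\operatorname{Im}\omega}\,\frac{\overline F}{|F|}
\]
satisfies $|\nabla X|\le C(|\nabla\omega|+|F'/F|)$ off these zeros. Hence
$\|X\|_{W^{1,1}(B_{1/2})}\le C(1+N)$. Let $\chi=f_0(2\,\cdot)$ and
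$u_s=\max\{-1,\min\{1,u/s\}\}$. Then
\[
 \frac1s\int_{\{|u|<s\}}\chi|\nabla u|\,dx
 =-\int u_s\dv(\chi X)\,dx\le C(1+N).
\]
The function $u$ is $C^1$ and has finitely many critical points in
$B_{1/2}$. As $s\downarrow0$, the lower limit of the left side is
therefore at least $2\cH^1(Z\cap B_{1/4})$.

(ii) Suppose that $\phi$ has no zero in $B_{1/4}$. Test its equation with
$\chi^2/\phi$, where $\chi=f_0(4\,\cdot)$. This gives
$\int\chi^2\,dV\le\|\chi\|_H^2=\|f_0\|_H^2$, contrary to the hypothesis.
So $\phi(x)=0$ for some $x\in B_{1/4}$. Let
$s=\frac1{16}(\eta_0/\|V\|_\alpha)^{1/\alpha}\le\frac1{16}$. After
rescaling, Lemma~\ref{lem:local} applies on $B(x,4s)$. By the maximum and
minimum principles, $Z$ meets every circle about $x$ of radius at most
$s$. Hence $\cH^1(Z)\ge s$.
\end{proof}

The following estimates are proved in Appendix~\ref{sec:gmc}.

\begin{lemma}\label{lem:kpz}
Let $U\Subset D$ be nonempty and open.
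\begin{enumerate}
\item[(i)] For $0<q\le1$, $r\le1$ and $B(z,r)\subset U$, we have
$\E\|\mu^{z,r}|_{B_{1/2}}\|_\alpha^q\le C_Ur^{\zeta(q)}$.
\item[(ii)] Let $\delta>0$ be small and
$r=L^{-1/(\gamma(Q-\gamma\theta))}$. Almost surely, for all large $L$, at
least $r^{-1}L^{\theta-2\delta}$ points $z\in\Lambda_r(U)$ satisfy
\[
 L\mu^{z,r}(B_{1/8})\ge L^{-2\delta},\qquad
 L\|\mu^{z,r}|_{B_{1/2}}\|_\alpha\le L^{2\delta}.
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final-proof}

Both quantities are monotone in $U$. It therefore suffices to treat
countably many sets, and we fix one nonempty open $U\Subset D$.

\emph{The nodal count.}
Put $b=1+2/(2-\gamma^2/2)$ and fix $0<\delta<1/C_6$. Choose
$K\ge\Gamma_b/\delta$, and then choose $\eta$ small. With $r$ and $P$ as
in Lemma~\ref{lem:many-traps}, the family
\[
 \mathcal D_L=\{B(z,r/P):z\in\Lambda_r(U)\}
\]
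satisfies the hypotheses of Proposition~\ref{prop:growth} with this $b$.

Let $L/2<\lambda_n\le L$, and let $z$ be one of the points supplied by
Lemma~\ref{lem:many-traps}. The disc $B(z,r/P)$ is admissible for
$\lambda_n$. Indeed, the annulus $\{P/4<|x|<4P\}$ meets at most five of
the $A_i$, so \eqref{eq:trap} bounds the norm in (A1) by $C\eta\le\eta_0$.
Condition (A2) follows from Lemma~\ref{lem:trap}(i) on $B_{4P}$. By
Proposition~\ref{prop:growth}, $\phi_n(z)\ne0$ and
\[
 \max_{\partial B(z,r/P)}|\phi_n|\le L^{\Gamma_b}|\phi_n(z)|
 \le P^K|\phi_n(z)| .
\]
Lemma~\ref{lem:trap}(ii) now gives a nodal domain of $\phi_n$ inside
$B(z,r/P^2)$. These discs are disjoint and lie in $U$. Hence
$\cN_n(U)\ge\lambda_n^{1-C_6\delta}$ for all large $n$.

The restrictions of $\phi_n$ to its nodal domains lie in $H_0^1(D)$, are
mutually orthogonal in both $H_0^1(D)$ and $L^2(\mu)$, and have Rayleigh
quotient $\lambda_n$. By the min--max principle and
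Proposition~\ref{prop:gaps},
$\cN_n(D)\le\#\{j:\lambda_j\le\lambda_n\}=n$. Let $\delta\downarrow0$
along a sequence and use Lemma~\ref{lem:counting}. We obtain
\begin{equation}\label{eq:sandwich}
 \lambda_n^{1-o(1)}\le\cN_n(U)\le\cN_n(D)\le n\le\lambda_n^{1+o(1)} .
\end{equation}
This proves \eqref{eq:main-count}, and shows that
$\log\lambda_n/\log n\to1$.

\emph{The upper bound on length.}
Consider the dyadic squares $S$ that meet $U$ and have side
$\ell_S\le\ell_0$. Here $\ell_0\le1/32$ is a fixed dyadic number, so small
that all the discs $B(z_S,32\ell_S)$ about the centres $z_S$ lie in one
open set $U'\Subset D$. Put $Y_S=\|\mu^{z_S,4\ell_S}|_{B_4}\|_\alpha$ and
fix $\theta<q<1$, so that $\zeta(q)>1$. By Lemma~\ref{lem:kpz}(i),
\begin{equation}\label{eq:summable}
 \E\sum_S\ell_SY_S^q\le C\sum_{k\ge0}2^{k(1-\zeta(q))}<\infty .
\end{equation}

Let $\mathcal S_L$ consist of the maximal squares with $LY_S\le\eta_0$.
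If $\mu$ is $L$-regular, every square of side at most $L^{-3/\alpha}$
satisfies this inequality. The squares of $\mathcal S_L$ thus cover $U$
and have sides at least $L^{-3/\alpha}/2$. Each of them either has side
$\ell_0$ or has a parent that violates the inequality. Hence, by
\eqref{eq:summable}, almost surely
\[
 \sum_{S\in\mathcal S_L}\ell_S
 \le C_U+2(L/\eta_0)^q\sum_S\ell_SY_S^q=O(L^q).
\]

Apply Proposition~\ref{prop:growth}, with a suitable $b$, to the
deterministic family of all discs $B(z_S,4\ell_S)$ with
$\ell_S\ge L^{-3/\alpha}/2$. If $L/2<\lambda_n\le L$ and
$S\in\mathcal S_L$, the corresponding disc is light for $\lambda_n$, and
$S\subset B(z_S,\ell_S)$. Then \eqref{eq:light-max}, \eqref{eq:growth} and
Lemma~\ref{lem:length}(i) give $\cH^1(Z_n\cap S)\le C\ell_S\log L$.
Summing over $\mathcal S_L$, we find
\begin{equation}\label{eq:length-upper}
 \cH^1(Z_n\cap U)=O(\lambda_n^q\log\lambda_n).
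\end{equation}

\emph{The lower bound on length.}
Fix a small $\delta>0$. For large $n$, choose a power of two $L$ with
$L^{1+3\delta}\le\lambda_n\le L^{1+4\delta}$. For each point $z$ in
Lemma~\ref{lem:kpz}(ii), the measure $V=\lambda_n\mu^{z,r}|_{B_{1/2}}$
satisfies $V(B_{1/8})\ge L^\delta$ and $\|V\|_\alpha\le L^{6\delta}$. By
Lemma~\ref{lem:length}(ii), the disc $B(z,r)$ contains nodal length at
least $crL^{-6\delta/\alpha}$. The discs are disjoint, so
\begin{equation}\label{eq:length-lower}
 \cH^1(Z_n\cap U)\ge cL^{\theta-2\delta-6\delta/\alpha}
 \ge\lambda_n^{\theta-C\delta}.
\end{equation}

Let $q\downarrow\theta$ in \eqref{eq:length-upper} and
$\delta\downarrow0$ in \eqref{eq:length-lower}, both along sequences.
Together with \eqref{eq:sandwich}, this proves \eqref{eq:main-length}.
\qed

\appendix
\section{GMC estimates on small discs}\label{sec:gmc}

Constants in this appendix may depend on $U$. For $B(z,r)\subset U$, the
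Markov property gives $h(z+r\,\cdot)=h^z+\hh^z$ on $B_1$. Here $h^z$ is a
zero-boundary GFF, and $\hh^z$ is an independent harmonic function with
$\hh^z(0)=h_r(z)$. As $z$ ranges over $\Lambda_r(U)$, the fields $h^z$ are
independent of each other and of the whole family $(\hh^z)$. By
\eqref{eq:scaling},
\begin{equation}\label{eq:markov}
 \mu^{z,r}=r^{\gamma Q}e^{\gamma\hh^z}\mu_{h^z}\quad\text{on }B_1 .
\end{equation}
The covariance of $\hh^z$ is $\log(1/r)-\log|1-x\bar y|+O(1)$. On
$B_{3/4}$, therefore, $\hh^z$ has variance $\log(1/r)+O(1)$ and
$\hh^z-\hh^z(0)$ has bounded variance. By the mean value property,
\begin{equation}\label{eq:harmonic-sup}
 \E\sup_{B_{1/2}}|\hh^z-\hh^z(0)|\le C .
\end{equation}

\begin{lemma}\label{lem:thick}
Let $0<t<2$ and $\delta>0$. Put $r=L^{-1/(\gamma(Q-t))}$ and
$\sigma_z=Lr^{\gamma Q}e^{\gamma h_r(z)}$. Almost surely, for all large
$L$,
\begin{equation}\label{eq:oscillation}
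 \sup_{B_{1/2}}|\hh^z-\hh^z(0)|\le(\log L)^{2/3}
 \qquad\text{for all }z\in\Lambda_r(U),
\end{equation}
and at least $r^{-(2-t^2/2)}L^{-\delta}$ points $z\in\Lambda_r(U)$ satisfy
$L^{-\delta}\le\sigma_z\le L^\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:harmonic-sup} and Gaussian concentration, the supremum in
\eqref{eq:oscillation} has a Gaussian tail, uniformly in $z$ and $r$. The
same is true of $\sup_{|x-z|\le3r}|h_r(x)-h_r(z)|$, by Dudley's bound,
because $\operatorname{Var}(h_r(x)-h_r(x'))\le C|x-x'|/r$. There are only
polynomially many points $z$. By the Borel--Cantelli lemma, both suprema
are eventually at most $(\log L)^{2/3}$ for all of them.

Hu, Miller and Peres \cite{HMP} proved that, for a zero-boundary GFF in a
disc, the set where $h_s(x)/\log(1/s)\to t$ as $s\downarrow0$ almost
surely has Hausdorff dimension $2-t^2/2$. By the Markov property, this
also holds for $h$ in a fixed disc compactly contained in $U$. Let
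$\delta'>0$ be small. Hausdorff dimension is countably stable. So there
are a random $s_0>0$ and a subset $E$ of this disc, of dimension greater
than $2-t^2/2-\delta'$, on which
\[
 |h_s(x)-t\log(1/s)|\le\delta'\log(1/s)\qquad\text{for all }s\le s_0 .
\]
Lower box dimension is at least Hausdorff dimension. For all large $L$,
therefore, at least $r^{-(2-t^2/2-\delta')}$ points of $\Lambda_r(U)$ lie
within $3r$ of $E$. Since $Lr^{\gamma(Q-t)}=1$, each of them has
$|\log\sigma_z|\le\gamma\delta'\log(1/r)+\gamma(\log L)^{2/3}$. It remains
to choose $\delta'$ small in terms of $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kpz}]
By \eqref{eq:harmonic-sup}, the variance bound and Gaussian concentration,
\[
 \E\exp\Bigl(q\gamma\sup_{B_{1/2}}\hh^z\Bigr)\le Cr^{-q^2\gamma^2/2}.
\]
Part (i) follows from \eqref{eq:markov}, independence and
\eqref{eq:frostman}.

For (ii), take $t=\gamma\theta\in(0,1)$ in Lemma~\ref{lem:thick}. The
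identity $\zeta(\theta)=1$ reads $1-t^2/2=t(Q-t)$, so
$r^{-(2-t^2/2)}=r^{-1}L^\theta$. For a large constant $C$, the event
\[
 \{\mu_{h^z}(B_{1/8})\ge C^{-1},\ \|\mu_{h^z}\|_\alpha\le C\}
\]
has probability at least $1/2$. These events are independent of each other
and of $(\hh^z)$. By Chernoff's bound and the Borel--Cantelli lemma, they
eventually occur at a quarter or more of the points counted in
Lemma~\ref{lem:thick}. At those points, \eqref{eq:markov} and
\eqref{eq:oscillation} give the required bounds.
\end{proof}

\section{The probability of a trap}\label{sec:trap-probability}

In this appendix $C$ depends only on $\gamma$. The threshold for $P$ may
also depend on $K$ and $\eta$.

\begin{lemma}\label{lem:trap-probability}
Let $h^0$ be a zero-boundary GFF on $B_1$, and let $\eta$ be small enough
in terms of $K$. For all large $P$ and all $\sigma\in[P^{-1},P]$, the
measure $V=\sigma\mu_{h^0}^{0,P^{-2}}$ satisfies
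\[
 \Pp\{V/3\text{ and }3V/2\text{ are $\eta$-traps on }B_{4P}\}\ge P^{-C}.
\]
\end{lemma}

\begin{proof}
Call a measure $W$ \emph{robust} on a disc if $W/4$ and $4W$ are both
$\eta$-traps there. Let $\hat h$ be the whole-plane GFF with
$\hat h_1(0)=0$. Modulo additive constants, its law is invariant under
translations and dilations. The process $s\mapsto\hat h_{e^s}(0)$,
$s\ge0$, is a standard Brownian motion, and its increments after time $s$
are independent of $\hat h|_{B_{e^s}}$.

\emph{Step 1: a trap of infinite length.}
Let $\nu=\langle x\rangle^{-\gamma(Q+1)}\mu_{\hat h}$. By
\eqref{eq:scaling},
\[
 \bigl\|(\nu|_{A_i})^{0,2^i}\bigr\|_\alpha
 \le2^{-\gamma i}e^{\gamma\hat h_{2^i}(0)}Y_i ,\qquad i\ge1,
\]
where the $Y_i$ are identically distributed and integrable. Almost surely
these norms are finite and tend to zero.

Put $\chi_j=f_0((\cdot-x_j)/\varepsilon)$ and
\[
 I_j=\Bigl(\int\chi_j\,d\nu\Bigr)^{-1}
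 \sup_x\int\log^+\frac\varepsilon{|x-y|}\,\chi_j(y)\,\nu(dy).
\]
This variable is finite, and by invariance its law depends on neither $j$
nor $\varepsilon$. For small $\eta$, the event $\max_jI_j<1/(100\eta)$
thus has positive probability. On it, choose rationals $c_j>0$ with
$8<\eta^{-2}c_j\int\chi_j\,d\nu<25$. For an integer $i_0\ge2$ and a
rational $\tau\in(0,1)$, define $f\in C_c^\infty(\CC)$ by
\[
 e^{\gamma f}=1-(1-\tau)f_0(2^{-i_0}\,\cdot)+\sum_jc_j\chi_j .
\]
If $i_0$ is large, and $\tau$ is then taken small, the measure
$e^{\gamma f}\nu$ is robust on every disc $B_{4P}$ with $P\ge1$. There are
only countably many choices of $f$. So for one deterministic $f$,
depending on $K$ and $\eta$, this property has probability $p_0>0$. Fix
this $f$. It equals $\gamma^{-1}\log\tau$ on $\partial B_1$.

\emph{Step 2: the cost of the drift.}
Let $E_P$ be the event that $\tau\mu_{\hat h}$ is robust on $B_{4P}$ and
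$|\hat h_{4P}(0)|\le(Q+2)\log P$. The function
\[
 F_P=f-\gamma^{-1}\log\tau-(Q+1)\log\min\{\langle x\rangle,4P\}
\]
vanishes on $\partial B_1$, and
$\|F_P\|_H^2\le2\|f\|_H^2+2(Q+1)^2\log(4P)$. On $B_{4P}$ we have
$\tau\mu_{\hat h+F_P}=e^{\gamma f}\nu$. Hence, for large $P$, the field
$\hat h+F_P$ belongs to $E_P$ with probability at least $p_0/2$. The
Cameron--Martin theorem and the Cauchy--Schwarz inequality give
\[
 \Pp(E_P)\ge(p_0/2)^2\exp(-\|F_P\|_H^2)\ge P^{-C}.
\]

\emph{Step 3: the normalization.}
The field $\tilde h=\hat h(P^2\,\cdot)-\hat h_{P^2}(0)$ has the law of
$\hat h$, and
\[
 \sigma\mu_{\tilde h}^{0,P^{-2}}=a\,\tau\mu_{\hat h},\qquad
 a=\sigma\tau^{-1}P^{-2\gamma Q}e^{-\gamma\hat h_{P^2}(0)} .
\]
The increment $\hat h_{P^2}(0)-\hat h_{4P}(0)$ is a centred Gaussian of
variance $\log(P/4)$, independent of $\hat h|_{B_{4P}}$. On $E_P$, the
condition $1\le a\le2$ asks it to lie in an interval of length
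$\gamma^{-1}\log2$ contained in $[-C\log P,C\log P]$. Therefore
$\Pp(E_P\cap\{1\le a\le2\})\ge P^{-C}$.

Finally, write $\tilde h=h^0+\hh$ on $B_1$, where $\hh$ is harmonic and
$\hh(0)=0$. Then
\begin{equation}\label{eq:flat}
 \sup_{B_{4/P}}|\hh|\le CP^{-1}\sup_{B_{1/2}}|\hh| .
\end{equation}
The right side is at most $P^{-1/2}$ outside an event of probability
$O(e^{-cP})$. With probability at least $P^{-C}$, the density of $V$ with
respect to the robust measure $\tau\mu_{\hat h}$ thus lies in $[3/4,8/3]$
on $B_{4P}$. Both $V/3$ and $3V/2$ are then $\eta$-traps.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many-traps}]
Take $t=\gamma$ in Lemma~\ref{lem:thick}. Then
$\gamma(Q-t)=2-\gamma^2/2$, and eventually at least $L^{1-\delta}$ points
$z\in\Lambda_r(U)$ have $\sigma_z\in[P^{-1},P]$. Condition on $(\hh^z)$.
At these points, the events of Lemma~\ref{lem:trap-probability} for
$h^0=h^z$ and $\sigma=\sigma_z$ are independent, and each has probability
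at least $L^{-C\delta}$. Put $C_6=C+2$. By Chernoff's bound and the
Borel--Cantelli lemma, at least $L^{1-C_6\delta}$ of them occur for all
large $L$. By \eqref{eq:markov},
\[
 \lambda\mu^{z,r/P^2}
 =\frac\lambda L\,e^{\gamma[\hh^z(P^{-2}\,\cdot)-\hh^z(0)]}\,
   \sigma_z\mu_{h^z}^{0,P^{-2}} .
\]
By \eqref{eq:oscillation} and the estimate \eqref{eq:flat}, the
exponential factor is $1+o(1)$ on $B_{4P}$, uniformly in $z$. For
$\lambda\in[L/2,L]$, the left side therefore lies between the two traps of
Lemma~\ref{lem:trap-probability}, and is itself an $\eta$-trap.
\end{proof}

\end{document}
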